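\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\NT}{\mathbf{N}}
\newcommand{\p}{\partial}
\newcommand{\epsi}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
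\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ch}{\operatorname{Ch}}

\beg\begin{document}

\title[Solvability of the mixed problem]{A geometric characterization of solvability for the Dirichlet-conormal problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions on the Dirichlet part $\cD$ for the mixed Dirichlet-conormal problem in $\bR^d$, $d\ge3$, to have an $L^p$ theory. On a Lipschitz domain with an arbitrary measurable $\cD$, the problem for the Laplacian is solvable with the non-tangential maximal function of the gradient in $L^q$, for some $q>1$, if and only if $\cD$ can be covered at every scale by balls in which it has a definite density and whose radii obey a packing condition of dimension less than $d-2$. The criterion is the same for variable coefficients whenever the two pure problems are solvable. With Hausdorff content in place of surface measure, it characterizes the $W^{1,p}$ estimate for some $p>2$, for bounded measurable coefficients on uniform domains. This includes the Dirichlet problem on an arbitrary bounded open set.
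\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\bR^d$, $d\ge 3$, be a bounded domain whose boundary is split into a Dirichlet part $\cD$ and a conormal part $\cN$. This paper concerns the problem
\begin{equation}\label{eq-main}
\begin{cases}
Lu=D_if_i&\text{in }\Omega,\\
\p_\nu u=f_in_i+g_\cN&\text{on }\cN,\\
u=g_\cD&\text{on }\cD,
\end{cases}
\end{equation}
where $Lu=D_i(a_{ij}D_ju)$ and $\p_\nu u=a_{ij}D_ju\,n_i$. The coefficients are real and measurable, and for some $\Lambda\in(0,1]$,
$$
a_{ij}\xi_i\xi_j\ge\Lambda|\xi|^2,\qquad |a_{ij}|\le\Lambda^{-1}.
$$

A solution in $W^{1,2}$ exists whatever the shape of $\cD$, but any further regularity depends on that shape. Two estimates are commonly used to measure it: the $W^{1,p}$ estimate with $p>2$, and the $L^q$ estimate, $q>1$, for the non-tangential maximal function of the gradient. We determine the sets $\cD$ for which each of them holds.

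The first estimate goes back to Meyers \cite{Me} for the Dirichlet problem and to Gr\"oger \cite{Gr} for the mixed problem. It is known when $\cD$ is Ahlfors regular \cite{HJKR} and under capacity density conditions \cite{KK,ACM}. For coefficients of small oscillation on Reifenberg flat domains, Choi, Dong, and Li \cite{CDL} reached the optimal range $4/3<p<4$ when the interface between $\cD$ and $\cN$ is flat. Dong and Li \cite{DL} obtained explicit ranges of both $p$ and $q$ for interfaces close to Lipschitz graphs. They set the goal of finding the weakest assumptions on the decomposition, which is the starting point of the present work.

For the pure problems on Lipschitz domains, the second estimate is due to Jerison and Kenig \cite{JK}, Verchota \cite{V}, and Dahlberg and Kenig \cite{DK}. Kenig \cite[Problem 3.2.15]{K} asked under which conditions it holds for the mixed problem. Brown \cite{B} gave an angle condition that yields $q=2$. Ott and Brown \cite{OB} proved solvability for $q$ near $1$ when the interface is Lipschitz. Taylor, Ott, and Brown \cite{TOB} replaced this by a corkscrew condition on $\cD$ together with a dimension bound on the interface. Explicit exponents were found in \cite{BC,DL}, and Dong and Ulmer \cite{DU} recently treated variable coefficients. All these conditions are sufficient ones, and all force $\cD$ to be uniformly large near each of its points. To our knowledge, no characterization was known for either estimate in dimensions $d\ge3$.

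We show that both are governed by one \emph{gap condition}, Assumption \ref{ass-gap}. It allows $\cD$ to be sparse over arbitrarily long ranges of scales, provided that over such a range it looks like a set of dimension strictly less than $d-2$. Theorem \ref{thm-W1p} characterizes the $W^{1,p}$ estimate, and Theorem \ref{thm-ntm} the non-tangential estimate. For the Laplacian, Corollary \ref{cor-laplace} answers Kenig's question in the sense in which \cite{AHMMT} answers the corresponding question for the Dirichlet problem: it is a geometric criterion for solvability with some exponent. We do not compute the largest exponent for a given $\cD$, which depends on finer geometry and on the coefficients, and we do not treat $d=2$.

The reverse H\"older inequalities on which earlier proofs rest are false at sparse scales. We replace them by a version of Gehring's lemma \cite{Ge} with an extra term for the small pieces of $\cD$, and apply it once to the energy and once to the flux through $\cD$. The proof of necessity uses the weak Harnack inequality, as in the classical estimates around Wiener's criterion, to show that solutions decay very slowly across sparse scales. A dimension gap of a similar kind was found by Koskela and Zhong \cite{KZ} as a necessary condition for Hardy's inequality.

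Section \ref{sec-setup} contains the statements and examples, and Section \ref{sec-gehring} the Gehring-type lemma. Sufficiency is proved in Sections \ref{sec-W1p} and \ref{sec-ntm}, and necessity in Section \ref{sec-nec}.

\section{Problem set up and main results}\label{sec-setup}

We write $\Omega_r(x)=\Omega\cap B_r(x)$ and $\Delta_r(x)=\p\Omega\cap B_r(x)$. The surface measure is $\sigma$, and $(f)_E$ is the average of $f$ over $E$. The content $\cH^\beta_\infty(E)$ is the infimum of $\sum r_i^\beta$ over coverings of $E$ by balls of radii $r_i$. A set is polar if its Newtonian capacity is zero. Polar sets are $\cH^\beta$-null for $\beta>d-2$, and $\cH^\alpha$-null sets are polar for $\alpha<d-2$; see \cite[Chapter 5]{AH}.

We work in two settings. Each comes with a size $\fs$ of dimension $\beta$ and a class of negligible sets.
\begin{itemize}
\item[(A)] $\Omega$ is a bounded uniform domain in the sense of Jones \cite{J}, and $\cD\subset\overline\Omega$ is closed and not polar. We take $\fs=\cH^\beta_\infty$ for some $\beta\in(d-2,d]$. Negligible means polar.
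\item[(B)] $\Omega$ is a bounded Lipschitz domain, and $\cD\subset\p\Omega$ is measurable with $\sigma(\cD)>0$. We take $\fs=\sigma$ and $\beta=d-1$. Negligible means $\sigma$-null.
\end{itemize}
In both, $\cN=\p\Omega\setminus\cD$. Lipschitz domains and sufficiently flat Reifenberg domains are uniform \cite{LMS}. Setting (A) contains the Dirichlet problem on any bounded open set $U$: let $\Omega$ be a large ball and $\cD=\overline\Omega\setminus U$.

A ball $B$ of radius $r$ is called \emph{$\epsi$-thick} if $\fs(\cD\cap B)\ge\epsi r^\beta$.

\begin{assumption}[gap condition]\label{ass-gap}
There are $\epsi>0$, $M\ge1$, and $\alpha\in(0,d-2)$ with the following property. For every ball $B$ of radius $r$, the set $\cD\cap B$ is covered, up to a negligible set, by $\epsi$-thick balls whose radii satisfy
$$
\sum_i r_i^\alpha\le Mr^\alpha.
$$
\end{assumption}

We recall some standard facts; see \cite{J,HaK,AH}. On a uniform domain, $|\Omega_r(x)|\approx r^d$ for $x\in\overline\Omega$ and $r\lesssim\diam\Omega$. There is a dilation factor $K$ such that
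\begin{equation}\label{eq-poincare}
\big(|u-(u)_{\Omega_r(x)}|^t\big)^{1/t}_{\Omega_r(x)}\le Cr\big(|Du|^s\big)^{1/s}_{\Omega_{Kr}(x)}
\end{equation}
for $t=s\ge1$, and for $t=2$, $s\ge 2d/(d+2)$. Every $u\in W^{1,2}(\Omega)$ extends to $W^{1,2}(\bR^d)$. Outside a polar set, every $z\in\overline\Omega$ is a Lebesgue point of $u$, with value $u^*(z)=\lim_{t\to0}(u)_{\Omega_t(z)}$. We say that $u$ \emph{vanishes on} $E$ if $u^*=0$ on $E$ up to a negligible set, and we put
$$
V=\{u\in W^{1,2}(\Omega):u\text{ vanishes on }\cD\},\qquad \fa(u,\phi)=\int_\Omega a_{ij}D_juD_i\phi\,dx.
$$
In setting (A), $V$ is the usual space $W^{1,2}_\cD(\Omega)$, the closure of the restrictions of functions in $C_c^\infty(\bR^d\setminus\cD)$; see \cite[Theorem 9.1.3]{AH}. In both settings $V$ is closed and contains no nonzero constant, so
\begin{equation}\label{eq-sobolev}
\|u\|_{L^{2d/(d-2)}(\Omega)}\le C\|Du\|_{L^2(\Omega)},\qquad u\in V.
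\end{equation}
Constants may depend on $\Omega$, $\cD$, the operator, and the exponents, but never on the data, the location, or the scale.

\begin{lemma}[Poincar\'e inequality on thick balls]\label{lem-thick}
Let $x\in\overline\Omega$ in setting (A), or $x\in\p\Omega$ in setting (B). Suppose that $B_r(x)$ is $\epsi$-thick and that $u$ vanishes on $\cD\cap B_r(x)$. After increasing $K$, we have
$$
(|u|)_{\Omega_r(x)}\le C_\epsi r\big(|Du|^s\big)^{1/s}_{\Omega_{Kr}(x)}
$$
for $s\ge1$ with $s>d-\beta$ in setting (A), and for $s=1$ in setting (B).
\end{lemma}

\begin{proof}
In (B) this follows from the trace inequality in $W^{1,1}$ and \eqref{eq-poincare}. In (A) we follow \cite[Theorem 5.9]{HeK}. Let $a=|(u)_{\Omega_r(x)}|$, and let $z\in\cD\cap B_r(x)$ with $u^*(z)=0$. Telescoping gives $a\lesssim\sum_t t(|Du|^s)^{1/s}_{\Omega_{Kt}(z)}$, summed over $t=2^{1-j}r$, $j\ge0$. Since $s>d-\beta$, one of these $t$ satisfies
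$$
\int_{\Omega_{Kt}(z)}|Du|^s\gtrsim a^st^\beta r^{d-s-\beta}.
$$
The Vitali covering lemma now gives $\epsi a^sr^{d-s}\lesssim\int_{\Omega_{(2K+1)r}(x)}|Du|^s$, and \eqref{eq-poincare} finishes the proof.
\end{proof}

For $f=(f_i)\in L^2(\Omega)$ and zero boundary data, the weak solution of \eqref{eq-main} is the unique $u\in V$ with $\fa(u,\phi)=\int_\Omega f_iD_i\phi$ for all $\phi\in V$. We consider the estimate
\begin{equation}\label{eq-W1p}
\|u\|_{W^{1,p}(\Omega)}\le C\|f\|_{L^p(\Omega)}\quad\text{for all }f\in L^p(\Omega).
\end{equation}

\begin{theorem}\label{thm-W1p}
In setting (A), the following are equivalent.
\begin{itemize}
\item[(a)] The gap condition holds for some $\beta>d-2$.
\item[(b)] For every $\Lambda$ there is $p_0>2$ such that \eqref{eq-W1p} holds for all $p\in(2,p_0)$ and all $L$ with ellipticity constant $\Lambda$.
\item[(c)] The estimate \eqref{eq-W1p} holds for some $L$ and some $p>2$.
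\end{itemize}
Under (c), one can take $\beta=d-p/(p-1)$ and any $\alpha\in(0,d-2)$ with $\alpha>d-p$.
\end{theorem}

We turn to inhomogeneous boundary data. Here we work in setting (B), with $f=0$ and $a_{ij}=a_{ji}$. With $\delta(y)=\dist(y,\p\Omega)$, put
$$
\NT(Du)(x)=\sup\Big\{\big(|Du|^2\big)^{1/2}_{B_{\delta(y)/2}(y)}:\ y\in\Omega,\ |y-x|<\varkappa\delta(y)\Big\},\qquad x\in\p\Omega,
$$
where $\varkappa$ is large and fixed. We write $\p_\nu u=g\in L^1(\p\Omega)$ if $\fa(u,\phi)=\int_{\p\Omega}g\phi\,d\sigma$ for all Lipschitz $\phi$. If $u\in W^{1,2}(\Omega)$, this identity extends to all bounded $\phi\in W^{1,2}(\Omega)$. By \cite{KP}, a solution with $\NT(Du)\in L^q$, $q>1$, has a conormal derivative, and
\begin{equation}\label{eq-conormal}
\|\p_\nu u\|_{L^q(\p\Omega)}\le C\|\NT(Du)\|_{L^q(\p\Omega)}.
\end{equation}

\begin{definition}\label{def-solv}
The mixed problem is \emph{solvable in $L^q$} if for all $g_\cN\in L^\infty(\cN)$ and Lipschitz $g_\cD$ on $\p\Omega$ there is $u\in W^{1,2}(\Omega)$ with $Lu=0$, $u=g_\cD$ a.e.\ on $\cD$, $\p_\nu u=g_\cN$ a.e.\ on $\cN$, and
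\begin{equation}\label{eq-ntm}
\|\NT(Du)\|_{L^q(\p\Omega)}\le C\|g_\cN\|_{L^q(\cN)}+C\|g_\cD\|_{W^{1,q}(\p\Omega)}.
\end{equation}
\end{definition}

Such a $u$ satisfies $\fa(u,\phi)=\int_\cN g_\cN\phi\,d\sigma$ for all $\phi\in V$, so it is the variational solution.

\begin{assumption}[pure problems]\label{ass-pure}
The elliptic measure of $L$ is in $A_\infty(\sigma)$. Moreover, there is $q_0>1$ such that for $q\in(1,q_0]$, every $u\in W^{1,2}(\Omega)$ with $Lu=0$ satisfies
$$
\|\NT(Du)\|_{L^q}\le C\|\p_\nu u\|_{L^q},\qquad \|\NT(Du)\|_{L^q}\le C\|u\|_{W^{1,q}(\p\Omega)},
$$
the first when $\p_\nu u\in L^q$ and the second when the trace of $u$ is Lipschitz.
\end{assumption}

For the Laplacian this holds on every Lipschitz domain with $q_0=2$, by \cite{Da,V,DK}. For coefficients with a small Carleson norm, see \cite{DPR}. The pure Neumann problem can fail when the Carleson norm is large \cite{Mo}.

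\begin{theorem}\label{thm-ntm}
Consider setting (B).
\begin{itemize}
\item[(i)] If the mixed problem for some $L$ is solvable in $L^q$ for some $q>1$, then the gap condition holds, with any $\alpha\in(0,d-2)$ such that $\alpha>d-1-q$.
\item[(ii)] If the gap condition holds and $L$ satisfies Assumption \ref{ass-pure}, then there is $q_1>1$ such that the mixed problem is solvable in $L^q$ for all $q\in(1,q_1)$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor-laplace}
Let $\Omega$ be a bounded Lipschitz domain and let $\cD\subset\p\Omega$ be measurable with $\sigma(\cD)>0$. The gap condition of setting (B) holds if and only if there is $q>1$ with the following property. For all $g_\cN\in L^q(\cN)$ and $g_\cD\in W^{1,q}(\p\Omega)$, there is a harmonic function $u$ with $\NT(Du)\in L^q(\p\Omega)$ such that $u=g_\cD$ a.e.\ on $\cD$ and $\p u/\p n=g_\cN$ a.e.\ on $\cN$, in the sense of non-tangential limits. In that case $u$ is unique and satisfies \eqref{eq-ntm}.
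\end{corollary}

If a fixed dilate of every ball meeting $\cD$ is thick, the gap condition holds with a single covering ball. This is the situation in the earlier results quoted above (for capacity density conditions, by \cite{Le}). To see when the condition fails, note that each covering ball which meets $B_r(x)$ satisfies $\epsi r_i^\beta\le\fs(\cD\cap B_{Cr}(x))$. So the condition implies, for some negligible set $Z$,
\begin{equation}\label{eq-test}
\frac{\cH^{d-2}_\infty(\cD\cap B_r(x)\setminus Z)}{r^{d-2}}\le C\Big(\frac{\fs(\cD\cap B_{Cr}(x))}{r^\beta}\Big)^{(d-2-\alpha)/\beta}.
\end{equation}
In the next two examples $\cD$ lies in a flat part of $\p\Omega$, and the conclusions hold in both settings.

\begin{example}
Let $\cD=\{(t,y)\in[0,1]\times\bR^{d-2}:|y|\le t^k\}$ with $k>1$. If $d\ge4$, covering $\cD$ by balls of radius comparable to its local width gives the gap condition with $\alpha=1$. If $d=3$, then \eqref{eq-test} fails at the tip. Thus a single cusp rules out both estimates for every exponent in $\bR^3$, while in higher dimensions both hold for some exponents.
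\end{example}

\begin{example}
Take well separated cubes of side $2^{-j}$ converging to a point, and let $\delta_j\to0$ and $k\ge1$. In the $j$th cube put discs of radius $2^{-j-2}\delta_j^k$ on a lattice of spacing $2^{-j}\delta_j$. Let $\cD$ be the closure of their union. The gap condition holds for $k=1$. It also holds for $k>(d-1)/(d-2)$, with $\alpha=(d-1)/k$. For all other $k$, \eqref{eq-test} fails at the radii $r\approx2^{-j}\delta_j^{d-1-k(d-2)}$. In particular, the condition is not monotone in $\cD$.
\end{example}

\section{A Gehring lemma with holes}\label{sec-gehring}

In this section the gap condition is assumed. To treat both settings together, put
\begin{equation}\label{eq-Xnm}
(X,n,m)=(\overline\Omega,d,2)\ \text{ in (A)},\qquad (X,n,m)=(\p\Omega,d-1,1)\ \text{ in (B)}.
\end{equation}
Then $X$ is Ahlfors $n$-regular and $n-m=d-2$. Here $|\cdot|$ and all integrals refer to the natural measure on $X$, and $\cM$ is the Hardy--Littlewood maximal operator on $X$.

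\subsection{Thick and sparse cubes}
Fix dyadic cubes on $X$, as in \cite{HyK}. They form nested Borel partitions, and generation $0$ consists of $X$. A cube $Q$ of generation $k$ has side length $\ell(Q)=2^{-k}\ell(X)$ and a center $x_Q\in Q$, with $Q\subset B_{\ell(Q)}(x_Q)$ and $|Q|\approx\ell(Q)^n$. Cubes of different generations are regarded as distinct, and $P\subset Q$ means that $P$ is $Q$ or one of its descendants. We put $\lambda Q=X\cap B_{\lambda\ell(Q)}(x_Q)$. We write $Q'\sim Q$ if $Q'$ has the same generation as $Q$ and meets $2Q$.

Let $K_0=3M^{1/\alpha}$. Call a cube $P$ \emph{thick} if $\fs(\cD\cap K_0P)\ge2^{-d}\epsi\,\ell(P)^\beta$. Define
$$
\Theta(Q)=\inf\sum_P\ell(P)^\alpha,\qquad c_Q=\Theta(Q)/\ell(Q)^\alpha,
$$
where the infimum is over families of thick cubes $P\subset Q$ that cover $\cD\cap Q$ up to a negligible set. We claim that
\begin{equation}\label{eq-cQ}
c_Q\le M_1\quad\text{for all }Q.
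\end{equation}
Indeed, apply the gap condition to $B_{\ell(Q)}(x_Q)$. If a covering ball meets $Q$ and has radius $r_i>\ell(Q)$, then $Q$ itself is thick, because $r_i\le M^{1/\alpha}\ell(Q)$. Otherwise, replace each ball by the cubes $P\subset Q$ that meet it and have $\ell(P)/2<r_i\le\ell(P)$. These cubes are thick, and there are boundedly many for each ball.

If $R$ is not thick, an admissible family for $R$ splits among its children. Hence
\begin{equation}\label{eq-super}
\sum_{R'\text{ a child of }R}\Theta(R')\le\Theta(R).
\end{equation}

Call $Q$ \emph{sparse} if there is no thick $P\subset Q$ with $\ell(P)\ge2^{-k_0}\ell(Q)$. We fix $k_0$ so large that two things hold. First, $X$ is not sparse; this is possible because $\cD$ is not negligible. Second, if $Q$ is sparse and thick cubes $P\subset Q$ satisfy $\sum\ell(P)^\alpha\le2M_1\ell(Q)^\alpha$, then $\sum|P|\le|Q|/2$; this is possible because $\alpha<n$. Note that
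\begin{equation}\label{eq-nonsparse}
\fs(\cD\cap(K_0+1)Q)\gtrsim\ell(Q)^\beta\quad\text{if $Q$ is not sparse}.
\end{equation}

For sparse $Q$, let $\Ch(Q)$ be the chain of cubes $R\supset Q$ such that $Q$, $R$, and all cubes between them are sparse. The parent of the largest of them is not sparse. If $Q$ is not sparse, put $\Ch(Q)=\{Q\}$.

\begin{lemma}\label{lem-carleson}
For every cube $R_0$ we have $\sum_{R\subset R_0,\ R\text{ sparse}}c_R|R|\le C|R_0|$.
\end{lemma}

\begin{proof}
Restrict the sums to cubes $R$ of generation at most $j$, and let $C_j<\infty$ be the best constant. It suffices to estimate the sum over $R\subset T$ for each maximal sparse $T\subset R_0$.

Choose a disjoint admissible family $\cP$ for $T$ with $\sum\ell(P)^\alpha\le2M_1\ell(T)^\alpha$. If $R\subset T$ lies in no member of $\cP$, then $\Theta(R)\le\sum_{P\in\cP,P\subset R}\ell(P)^\alpha$. These cubes $R$ contribute at most
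$$
C\sum_{P\in\cP}\ell(P)^\alpha\sum_{P\subset R\subset T}\ell(R)^{n-\alpha}\le C|T|.
$$
The others contribute at most $C_j\sum_P|P|\le C_j|T|/2$. Thus $C_j\le C+C_j/2$, so $C_j\le 2C$ for every $j$.
\end{proof}

We shall also use the following cut-off functions. Given $Q$ with side length $\ell$ and $\tau>0$, join nearly optimal families for the cubes $Q'\sim Q$ into one family $\cP$. Since $\alpha<d-2$, we can arrange that
\begin{equation}\label{eq-cover}
\sum_{P\in\cP}\ell(P)^{d-2}\le\ell^{d-2}\Big(\tau+\sum_{Q'\sim Q}c_{Q'}\Big).
\end{equation}
Let $\psi_P$ be a standard cut-off equal to $1$ on $B_{2\ell(P)}(x_P)$ and supported in $B_{3\ell(P)}(x_P)$. Let $\zeta$ be a standard cut-off equal to $1$ on $B_\ell(x_Q)$ and supported in $B_{2\ell}(x_Q)$. Then $\psi=\sup_P\psi_P$ is the limit in $W^{1,2}(\bR^d)$ of finite maxima, and
\begin{equation}\label{eq-psi}
\zeta(1-\psi)\in V,\qquad \int_{\bR^d}\big(|D\psi|^2+\ell^{-2}\psi^2\big)\,dx\le C\sum_{P\in\cP}\ell(P)^{d-2}.
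\end{equation}

\subsection{Level set argument}
In the applications of the next proposition, $\mu$ is the energy or the flux of a solution, and $a_Q$ is the size of the solution near $Q$.

\begin{proposition}\label{prop-gehring}
Given $s\in(0,m)$ and $K,C_0\ge1$, there is $p_0>m$ such that the following holds for $p\in(m,p_0)$. Let $\mu$ be a finite Borel measure on $X$, and let $G^m$ be the density of its absolutely continuous part. Let $F\in L^p(X)$, and put
$$
b_Q=(G^s)^{1/s}_{KQ}+(|F|^m)^{1/m}_{KQ}.
$$
Suppose there are numbers $a_Q\ge0$ such that for every cube $Q$,
\begin{align}
\mu(Q)&\le C_0\ell(Q)^nb_Q^m+C_0\ell(Q)^{n-m}\sum_{Q'\sim Q}c_{Q'}a_{Q'}^m,\label{eq-h1}\\
a_Q&\le C_0\sum_{R\in\Ch(Q)}\ell(R)b_R.\label{eq-h2}
\end{align}
Then $\mu$ is absolutely continuous, and $\|G\|_{L^p}\le C\|F\|_{L^p}+C\mu(X)^{1/m}$.
\end{proposition}

\begin{proof}
Since $\alpha<n-m$, we can fix $p_1\in(m,n-\alpha)$. Let $\eta=(n-\alpha-p_1)/2$ and
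$$
b^*(x)=\sup\{b_R:x\in5R\}\le C(\cM G^s)^{1/s}(x)+C(\cM|F|^m)^{1/m}(x).
$$
For $\lambda>0$, let $\cS$ be the family of maximal cubes with $\mu(Q)>\lambda^m|Q|$.

\emph{Step 1.} We show that
\begin{equation}\label{eq-level}
\sum_{Q\in\cS}|Q|\le C\lambda^{-p_1}\int_X\min(b^*,\lambda)^{p_1}.
\end{equation}
Let $Q\in\cS$. By \eqref{eq-h1}, either $b_Q\gtrsim\lambda$, or some $Q'\sim Q$ satisfies
\begin{equation}\label{eq-hole}
c_{Q'}^{1/m}a_{Q'}\gtrsim\lambda\ell(Q').
\end{equation}
In the first case $Q\subset\{b^*>c\lambda\}$. The same inclusion holds if $Q'$ is not sparse, by \eqref{eq-cQ} and \eqref{eq-h2}. It also holds if $b_R>\lambda$ for some $R\in\Ch(Q')$, since $Q\subset5R$. The cubes in $\cS$ are disjoint, so all these cubes contribute at most the right-hand side of \eqref{eq-level}.

For each remaining cube, $Q'$ is sparse and $b_R=\tilde b_R:=\min(b_R,\lambda)$ on $\Ch(Q')$. By \eqref{eq-cQ} we have $c_{Q'}^{p_1/m}\lesssim c_{Q'}$. So \eqref{eq-hole}, \eqref{eq-h2}, and H\"older's inequality give
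\begin{align*}
\lambda^{p_1}|Q|&\lesssim c_{Q'}\ell(Q')^{n-p_1}\sum_{R\in\Ch(Q')}\Big(\frac{\ell(R)}{\ell(Q')}\Big)^\eta\ell(R)^{p_1}\tilde b_R^{p_1}\\
&=\Theta(Q')\ell(Q')^\eta\sum_{R\in\Ch(Q')}\ell(R)^{p_1+\eta}\tilde b_R^{p_1}.
\end{align*}
Each $Q'$ arises from boundedly many $Q$. Fix a sparse $R$ and $k\ge0$. By \eqref{eq-super}, the sum of $\Theta(Q')$ over sparse $Q'$ with $R\in\Ch(Q')$ and $\ell(Q')=2^{-k}\ell(R)$ is at most $\Theta(R)$. Summing over $k$, we find that the remaining cubes satisfy
$$
\lambda^{p_1}\sum|Q|\lesssim\sum_{R\text{ sparse}}\Theta(R)\ell(R)^{p_1+2\eta}\tilde b_R^{p_1}\approx\sum_{R\text{ sparse}}c_R|R|\,\tilde b_R^{p_1}\lesssim\int_X\min(b^*,\lambda)^{p_1}.
$$
The last inequality is Carleson's embedding: apply Lemma \ref{lem-carleson} to the maximal cubes with $\tilde b_R^{p_1}>t$ and integrate in $t$. This proves \eqref{eq-level}.

\emph{Step 2.} Let $\lambda>\lambda_0:=(\mu(X)/|X|)^{1/m}$. Then $X\notin\cS$, so $\mu(Q)\lesssim\lambda^m|Q|$ for $Q\in\cS$ by maximality. The cubes in $\cS$ cover almost all of $\{G>\lambda\}$ and carry the singular part $\mu_{\rm sing}$. Therefore
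$$
\mu_{\rm sing}(X)+\int_{\{G>\lambda\}}G^m\le C\lambda^{m-p_1}\int_X\min(b^*,\lambda)^{p_1}.
$$
Let $m<p\le(m+p_1)/2$ and $T>\lambda_0$, and put
$$
I=T^{p-m}\mu_{\rm sing}(X)+\int_XG^m\min(G,T)^{p-m}<\infty.
$$
Multiplying by $\lambda^{p-m-1}$ and integrating over $(\lambda_0,T)$ gives
$$
\frac{I-\lambda_0^{p-m}\mu(X)}{p-m}\le C\int_X\min(b^*,T)^p.
$$
The weak type inequality $|\{\cM G^s>\lambda^s\}|\lesssim\lambda^{-s}\int_{\{G^s>\lambda^s/2\}}G^s$ yields
$$
\int_X\min\big((\cM G^s)^{1/s},T\big)^p\le C\int_XG^s\min(G,T)^{p-s}\le CI.
$$
The constants $C$ here do not depend on $p$ or $T$. Using also the maximal theorem for $|F|^m$ in $L^{p/m}$, we get
$$
I\le\lambda_0^{p-m}\mu(X)+C(p-m)I+C_p\|F\|_{L^p}^p.
$$
Choose $p_0$ with $C(p_0-m)\le1/2$, absorb the middle term, and let $T\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm-W1p}: regularity of weak solutions}\label{sec-W1p}

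We prove that (a) implies (b). Clearly (b) implies (c), and the remaining implication is proved in Section \ref{sec-nec}.

Fix $s$ with $\max\{2d/(d+2),d-\beta\}<s<2$. We apply Proposition \ref{prop-gehring} with
$$
d\mu=|Du|^2dx,\qquad G=|Du|,\qquad F=|f|,\qquad a_Q=|(u)_Q|,
$$
and with $K$ large enough to contain the dilations used below.

If $Q$ is not sparse, then $a_Q\lesssim\ell(Q)b_Q$ by \eqref{eq-nonsparse} and Lemma \ref{lem-thick}. For any cube $R$ with parent $\hat R$, \eqref{eq-poincare} gives $|(u)_R-(u)_{\hat R}|\lesssim\ell(R)b_R$. If $Q$ is sparse, we add these inequalities along $\Ch(Q)$ and apply Lemma \ref{lem-thick} to the parent of the largest cube of the chain. This proves \eqref{eq-h2}.

For \eqref{eq-h1}, let $\ell=\ell(Q)$, take $\zeta$ and $\psi$ from \eqref{eq-psi}, and put $w=u-(u)_Q(1-\psi)$. Then $\zeta^2w\in V$ and $Du=Dw-(u)_QD\psi$. Testing the equation with $\zeta^2w$ gives
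$$
\int_\Omega\zeta^2|Dw|^2\lesssim\int_{2Q}\big(\ell^{-2}|w|^2+|f|^2+a_Q^2|D\psi|^2\big).
$$
We use $|w|\le|u-(u)_Q|+a_Q\psi$, then \eqref{eq-poincare}, \eqref{eq-psi}, and \eqref{eq-cover}, and let $\tau\to0$. The result is
$$
\int_Q|Du|^2\lesssim\ell^db_Q^2+\ell^{d-2}a_Q^2\sum_{Q'\sim Q}c_{Q'}.
$$
Since $a_Q\le a_{Q'}+C\ell b_Q$ and $c_{Q'}\le M_1$, this is \eqref{eq-h1}.

Finally, $\mu(X)\lesssim\|f\|_{L^2}^2$ by the energy estimate. So Proposition \ref{prop-gehring} gives $\|Du\|_{L^p}\lesssim\|f\|_{L^p}$ for $2<p<p_0$. The bound for $u$ itself follows from \eqref{eq-poincare} and \eqref{eq-sobolev}. \qed

\section{Inhomogeneous boundary data}\label{sec-ntm}

We begin with facts that hold in both settings. Call $v\in W^{1,2}(\Omega)$ a \emph{subsolution in a ball $B$} if $\fa(v,\eta)\le0$ for all Lipschitz $\eta\ge0$ supported in $B$, and define supersolutions likewise. These notions do not involve $\cD$. Because of the volume growth and \eqref{eq-poincare}, the De Giorgi--Moser theory applies to them up to the boundary; see \cite{KS}. We use two of its results.
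\begin{itemize}
\item[(M1)] A nonnegative subsolution in $B_{2r}(x)$ satisfies $\sup_{\Omega_r(x)}v\le C_t(v^t)^{1/t}_{\Omega_{2r}(x)}$ for every $t>0$.
\item[(M2)] There are $K$ and $c_0\in(0,1)$ such that if $v$ is a nonnegative supersolution in $B_{Kr}(x)$ and $v\ge\lambda$ on half of $\Omega_r(x)$, then $v\ge c_0\lambda$ a.e.\ in $\Omega_r(x)$.
\end{itemize}
Next, suppose that $\fa(w,\phi)=\int_{\p\Omega}g\phi\,d\sigma$ for all $\phi\in V$, where $g\ge0$ (and the right-hand side is zero in setting (A)). If $w_+$ vanishes on $\cD\cap B$, then
\begin{equation}\label{eq-sub}
\fa(w_+,\eta)\le\int_{\p\Omega}g\eta\,d\sigma\quad\text{for Lipschitz $\eta\ge0$ supported in }B.
\end{equation}
To see this, test with $\eta\min(w_+/\tau,1)$, drop the nonnegative term, and let $\tau\to0$.

In the rest of this section we work in setting (B), under the hypotheses of Theorem \ref{thm-ntm}(ii).

\subsection{The flux through the Dirichlet part}
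For bounded $g$ on $\p\Omega$, let $u_g\in V$ solve $\fa(u_g,\phi)=\int_{\p\Omega}g\phi\,d\sigma$ for all $\phi\in V$. Define
$$
\mu_g(\phi)=\int_{\p\Omega}g\phi\,d\sigma-\fa(u_g,\phi),\qquad\phi\in W^{1,2}(\Omega).
$$
This functional vanishes on $V$. If $g\ge0$, then $u_g\ge0$. In that case, by \eqref{eq-sub}, $\mu_g$ is represented on Lipschitz functions by a nonnegative measure. This measure lives on $\p\Omega$ and has mass $\int g\,d\sigma$.

We also record a stability estimate. If $w\in V$ and $g\in L^1(\p\Omega)$ satisfy $\fa(w,\phi)=\int g\phi\,d\sigma$ for all bounded $\phi\in V$, then
\begin{equation}\label{eq-weak}
|\{x\in\Omega:|w|>\lambda\}|\le C(\|g\|_{L^1}/\lambda)^{d/(d-2)}.
\end{equation}
This follows from \eqref{eq-sobolev} by testing with $w$ truncated at $\pm\lambda$.

For $x\in\p\Omega$ and $r\lesssim\diam\Omega$, fix $y_r(x)\in\Omega_r(x)$ with $\delta(y_r(x))\gtrsim r$.

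\begin{lemma}\label{lem-flux}
Let $g\ge0$ be bounded, let $u=u_g$ and $y=y_r(x)$, and let $G$ be the density of the absolutely continuous part of $\mu_g$.
\begin{itemize}
\item[(a)] We have $u(y)\le Cr^{2-d}\|g\|_{L^1}$.
\item[(b)] If $g=0$ on $\Delta_{2r}(x)$, then $\sup_{\Omega_r(x)}u\le Cu(y)$.
\item[(c)] If $B_r(x)$ is $\epsi'$-thick, then $u(y)\le C_{\epsi'}r\,(G^{1/2})^2_{\Delta_r(x)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq-weak} and the interior Harnack inequality.

In (b), $u$ is a subsolution in $B_{2r}(x)$. Harnack chains give $u(z)\le C(r/\delta(z))^{C}u(y)$ in $\Omega_{2r}(x)$, and we apply (M1) with $t$ small.

For (c), let $\cG$ be the Dirichlet Green function of $L$ with pole $y$, and let $\omega=k\,d\sigma$ be the elliptic measure with the same pole. Put $b=cr^{d-2}u(y)$ with $c$ small. By the Harnack inequality and the maximum principle, $w=u-b\cG\ge0$ outside $B_{\delta(y)/2}(y)$. Also $w=0$ a.e.\ on $\cD$.

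Let $\phi\ge0$ be Lipschitz and vanish on $B_{3\delta(y)/4}(y)$, and let $\chi=(1-w/\tau)_+$. Then $\phi(1-\chi)\in V$. Since $\omega\ll\sigma$, the identity $-\fa(\cG,\phi\chi)=\int\phi\chi\,d\omega$ holds for the bounded $W^{1,2}$ function $\phi\chi$. Hence
\begin{align*}
\mu_g(\phi)=\mu_g(\phi\chi)&\ge-\fa(w,\phi\chi)-b\,\fa(\cG,\phi\chi)\\
&\ge-\int_\Omega\chi\,a_{ij}D_jwD_i\phi\,dx+b\int_\cD\phi\,d\omega.
\end{align*}
The first term in the last line tends to zero with $\tau$, because $Dw=0$ a.e.\ on $\{w=0\}$. Thus $G\ge bk$ a.e.\ on $\cD$.

By the $A_\infty$ property, $k\ge c_{\epsi'}r^{1-d}$ on $\Delta_r(x)$ outside a set of measure $\epsi'r^{d-1}/2$. So $G\gtrsim u(y)/r$ on a subset of $\Delta_r(x)$ of measure at least $\epsi'r^{d-1}/2$. This gives (c).
\end{proof}

\begin{proposition}\label{prop-flux}
There is $q_1>1$ such that for $1<q<q_1$ and bounded $g$, we have $\p_\nu u_g=g-G$, where $G=0$ a.e.\ on $\cN$ and $\|G\|_{L^q}\le C\|g\|_{L^q}$.
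\end{proposition}

\begin{proof}
By linearity we may assume $g\ge0$. Write $u=u_g$. We apply Proposition \ref{prop-gehring} with
$$
\mu=\mu_g,\qquad F=g,\qquad s=1/2,\qquad a_Q=u(y_{\ell(Q)}(x_Q)),
$$
and with $K$ large. By the Harnack inequality, $a_Q\approx a_{Q'}$ for $Q'\sim Q$.

\emph{Proof of \eqref{eq-h2}.} If $Q$ is not sparse, use \eqref{eq-nonsparse}, Lemma \ref{lem-flux}(c), and the Harnack inequality. Now let $Q$ be sparse, with chain $Q=R_0\subset\dots\subset R_J$. Put $r_j=\ell(R_j)$, and center all balls at $x_Q$. Split $g=g_0+\dots+g_J+g_\infty$ by restricting it to
$$
\Delta_{2r_0},\qquad \Delta_{2r_j}\setminus\Delta_{2r_{j-1}}\quad(1\le j\le J),\qquad \p\Omega\setminus\Delta_{2r_J}.
$$
Parts (a) and (b) of Lemma \ref{lem-flux} give
$$
u_{g_j}(y_{r_0})\lesssim r_j^{2-d}\int_{\Delta_{2r_j}}g\,d\sigma\lesssim r_jb_{R_j},\qquad 0\le j\le J.
$$
The parent of $R_J$ is not sparse. So parts (b) and (c), with the Harnack inequality, give
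$$
u_{g_\infty}(y_{r_0})\lesssim u_{g_\infty}(y_{r_J})\le u(y_{r_J})\lesssim r_Jb_{R_J}.
$$
Adding these bounds yields \eqref{eq-h2}.

\emph{Proof of \eqref{eq-h1}.} Let $\ell=\ell(Q)$. Write $g=g'+g''$, where $g'$ is the restriction of $g$ to $20Q$. The measure $\mu_{g'}$ has total mass $\int_{20Q}g\,d\sigma\lesssim\ell^{d-1}b_Q$. The function $u_{g''}$ is a subsolution in $B_{20\ell}(x_Q)$, and $0\le u_{g''}\lesssim a_Q$ in $\Omega_{10\ell}(x_Q)$ by Lemma \ref{lem-flux}(b).

Take $\cP$, $\psi_P$, $\psi$, and $\zeta$ as in \eqref{eq-cover} and \eqref{eq-psi}. The Caccioppoli inequality on $B_{4\ell(P)}(x_P)$ gives
$$
\mu_{g''}(\psi_P)=-\fa(u_{g''},\psi_P)\lesssim\ell(P)^{d-2}a_Q.
$$
Since $\zeta(1-\psi)\in V$ and $\psi$ is a limit of finite maxima of the $\psi_P$,
$$
\mu_{g''}(Q)\le\mu_{g''}(\zeta)=\mu_{g''}(\zeta\psi)\le\sum_{P\in\cP}\mu_{g''}(\psi_P)\lesssim\ell^{d-2}a_Q\Big(\tau+\sum_{Q'\sim Q}c_{Q'}\Big).
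$$
Letting $\tau\to0$ proves \eqref{eq-h1}.

Proposition \ref{prop-gehring} now shows that $\mu_g=G\,d\sigma$ with $\|G\|_{L^q}\lesssim\|g\|_{L^q}$. That is, $\p_\nu u=g-G$.

It remains to locate $G$. We have $\int G\zeta(1-\psi)\,d\sigma=0$, so $G=0$ a.e.\ on $Q\setminus\bigcup_P3P$. The cubes $P$ are thick, so $\bigcup_P3P\subset\{\cM1_{\cD\cap KQ}>c\}$. The weak type inequality gives
$$
\sigma(Q\cap\{G>0\})\le C\sigma(\cD\cap KQ)\quad\text{for every }Q.
$$
By Lebesgue differentiation, $G=0$ a.e.\ on $\cN$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-ntm}(ii)}
Let $1<q<\min(q_0,q_1)$. By Proposition \ref{prop-flux} and Assumption \ref{ass-pure}, for bounded $g$ we have
\begin{equation}\label{eq-ug}
\|\NT(Du_g)\|_{L^q}+\|\p_\nu u_g\|_{L^q}\le C\|g\|_{L^q},\qquad\p_\nu u_g=g\ \text{ a.e.\ on }\cN.
\end{equation}
Let $u$ be the variational solution with data $g_\cN$ and $g_\cD$. Let $v$ solve the pure Dirichlet problem with data $g_\cD$. By Assumption \ref{ass-pure} and \eqref{eq-conormal},
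$$
\|\NT(Dv)\|_{L^q}+\|\p_\nu v\|_{L^q}\lesssim\|g_\cD\|_{W^{1,q}}.
$$
The function $w=u-v\in V$ satisfies $\fa(w,\phi)=\int g\phi\,d\sigma$ for bounded $\phi\in V$, where $g=(g_\cN-\p_\nu v)1_\cN$.

Choose bounded $g_k\to g$ in $L^q$. By \eqref{eq-weak}, $u_{g_k}\to w$ in $L^1(\Omega)$. By \eqref{eq-ug}, the sequence is Cauchy in the norms that appear there, and hence also in $W^{1,1}(\Omega)$. So \eqref{eq-ug} holds with $w$ in place of $u_g$. Then $u=v+w$ has the properties in Definition \ref{def-solv}. \qed

\section{Necessity of the gap condition}\label{sec-nec}

We now prove that (c) implies (a) in Theorem \ref{thm-W1p}, and we prove Theorem \ref{thm-ntm}(i). We keep the notation \eqref{eq-Xnm}. In setting (B) we write $p$ for $q$, so that $p>m$ in both settings. Let $p'=p/(p-1)$, and in setting (A) take $\beta=d-p'$.

\subsection{Capacitary potentials}
Let $B=B_r(x)$ with $x\in X$ and $r\le1$. Let $\zeta$ be a standard cut-off equal to $1$ on $B$ and supported in $2B$. Define $h_B$ by
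$$
h_B-\zeta\in V,\qquad\fa(h_B,\phi)=0\quad\text{for all }\phi\in V.
$$
Testing with $(h_B-1)_+$ and $(h_B)_-$ shows that $0\le h_B\le1$. The function $1-h_B$ vanishes on $\cD\cap B$.

Put $H_B=|Dh_B|$ in (A) and $H_B=\NT(Dh_B)$ in (B). The hypothesis of solvability gives
\begin{equation}\label{eq-H}
\int_XH_B^p\le Cr^{n-p}.
\end{equation}
In (A) this is \eqref{eq-W1p} for $\zeta-h_B$, with $f_i=a_{ij}D_j\zeta$. In (B) it is \eqref{eq-ntm} with $g_\cD=\zeta$ and $g_\cN=0$.

\begin{lemma}\label{lem-small}
For every $\tau>0$ there are $\epsi,r_0>0$ such that $(h_B)_{\Omega\cap B}\le\tau$ whenever $r\le r_0$ and $2B$ is not $\epsi$-thick.
\end{lemma}

\begin{proof}
Write $h=h_B$. We first show that
\begin{equation}\label{eq-energy}
\fa(h,h)\le C\epsi^{1/p'}r^{d-2}.
\end{equation}
In (A), cover the compact set $\cD\cap\operatorname{supp}\zeta$ by finitely many balls with $\sum r_i^\beta\le\epsi(2r)^\beta$. For small $\epsi$ we have $r_i\le r$. Let $\psi$ be the maximum of standard cut-offs of these balls. Then $\|D(\zeta\psi)\|_{L^{p'}}^{p'}\lesssim\epsi r^{d-p'}$ and $h-\zeta\psi\in V$. So $\fa(h,h)=\fa(h,\zeta\psi)$, and \eqref{eq-energy} follows from H\"older's inequality and \eqref{eq-H}.

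In (B), since $\p_\nu h=0$ a.e.\ on $\cN$,
$$
\fa(h,h)=\int_\cD\zeta\,\p_\nu h\,d\sigma\le\|\p_\nu h\|_{L^p}\,\sigma(\cD\cap2B)^{1/p'}.
$$
Now \eqref{eq-energy} follows from \eqref{eq-conormal} and \eqref{eq-H}.

By \eqref{eq-sobolev} applied to $h-\zeta$, we have $(h)_\Omega\lesssim r^{(d-2)/2}$. The Sobolev inequality for $h-(h)_\Omega$ then gives
$$
(h)_{\Omega\cap B}\lesssim r^{1-d/2}\|Dh\|_{L^2}+r^{(d-2)/2}\lesssim\epsi^{1/(2p')}+r_0^{(d-2)/2}.\qedhere
$$
\end{proof}

From now on, $K$ is a dilation factor for which both (M2) and Lemma \ref{lem-thick} hold.

\begin{lemma}[slow decay]\label{lem-slow}
For every $\kappa\in(0,1)$ there are $\epsi,r_0>0$ with the following property. Let $z\in X$ and $Kt\le r_0$, and suppose that $B_{2Kt}(z)$ is not $\epsi$-thick. Let $u\ge0$ vanish on $\cD\cap B_{Kt}(z)$ and satisfy $\fa(u,\phi)=0$ for all $\phi\in V$. If $u\ge\lambda>0$ on half of $\Omega_t(z)$, then $u\ge c_0\lambda/2$ on half of $\Omega_{t'}(z)$ for every $t'\in[\kappa t,t]$.
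\end{lemma}

The point is that $c_0$, the constant in (M2), does not depend on $\kappa$.

\begin{proof}
Let $h=h_{B_{Kt}(z)}$ and $w=\lambda-u-\lambda h$. Then $w$ vanishes on $\cD\cap B_{Kt}(z)$, and $\fa(w,\phi)=0$ for $\phi\in V$. By \eqref{eq-sub},
$$
v=\lambda-w_+=\min(\lambda,u+\lambda h)
$$
is a nonnegative supersolution in $B_{Kt}(z)$. It equals $\lambda$ on half of $\Omega_t(z)$. So (M2) gives $u\ge\lambda(c_0-h)$ a.e.\ in $\Omega_t(z)$.

Apply Lemma \ref{lem-small} with $\tau$ a small multiple of $\kappa^d$. By Chebyshev's inequality, $h\le c_0/2$ on half of each $\Omega_{t'}(z)$ with $t'\in[\kappa t,t]$.
\end{proof}

\subsection{Construction of the covering}
Fix $\alpha\in(0,d-2)$ with $\alpha>n-p$. This is possible because $n-p<n-m=d-2$. Choose $\gamma>0$ such that
$$
n-p+\gamma p<\alpha,
$$
and define $\kappa$ by $\kappa^\gamma=c_0/2$. Take $\epsi$ and $r_0$ small enough for Lemma \ref{lem-slow} and for the uses of Lemma \ref{lem-small} and of Lebesgue's density theorem below.

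Since $X$ is compact, it suffices to cover $\cD\cap B_r(x)$ when $x\in X$ and $(2K+2)r\le r_0$. Let $B_0=B_{(2K+2)r}(x)$. If $2B_0$ is $\epsi$-thick, this single ball is the required covering. So assume that it is not, and put
$$
u=1-h_{B_0},\qquad H=H_{B_0}.
$$
By Lemma \ref{lem-small}, $u\ge1/2$ on half of $\Omega_r(z)$ for every $z\in\cD\cap B_r(x)$. For such $z$ define
$$
\rho(z)=\sup\{t\in(0,r]:B_{2Kt}(z)\text{ is $\epsi$-thick}\},
$$
with $\rho(z)=0$ if there is no such $t$. Apply Lemma \ref{lem-slow} successively with $t=r,\kappa r,\kappa^2r,\dots$, as long as $t>\rho(z)$. We obtain
\begin{equation}\label{eq-lower}
(u)_{\Omega_t(z)}\ge c(t/r)^\gamma\quad\text{for all $t>0$ with }\rho(z)\le t\le r.
\end{equation}

\emph{Points with $\rho(z)>0$.} Choose an $\epsi$-thick ball $B_z=B_{2Kt}(z)$ with $\rho(z)/2<t\le\rho(z)$. It contains $B_{\rho(z)}(z)$ and is contained in $B_0$. By \eqref{eq-lower} and Lemma \ref{lem-thick}, there is a fixed $K'$ with
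$$
(\rho(z)/r)^\gamma\lesssim(u)_{\Omega\cap B_z}\lesssim\rho(z)\,(H^p)^{1/p}_{X\cap K'B_z}.
$$
In (A) we used Lemma \ref{lem-thick} with $s=p$. In (B) we used it with $s=1$, together with the standard inequality $(|Du|)_{\Omega_t(z)}\lesssim(\NT(Du))_{\Delta_{Ct}(z)}$. Consequently,
\begin{equation}\label{eq-pack}
\Big(\frac{\rho(z)}r\Big)^\alpha\le\Big(\frac{\rho(z)}r\Big)^{n-p+\gamma p}\le Cr^{p-n}\int_{X\cap K'B_z}H^p.
\end{equation}
By the Vitali covering lemma, there are points $z_i$ such that the balls $K'B_{z_i}$ are disjoint and the balls $5K'B_{z_i}$ cover $\{\rho>0\}$. The latter balls are $(5K')^{-\beta}\epsi$-thick. By \eqref{eq-pack} and \eqref{eq-H}, their radii satisfy $\sum r_i^\alpha\le Cr^\alpha$.

\emph{Points with $\rho(z)=0$.} We show that they form a negligible set. In (B) this follows from Lebesgue's density theorem, since $\epsi$ is small.

In (A), because $H^p\in L^1$, we have $\int_{\Omega_t(z)}H^p=O(t^\alpha)$ as $t\to0$ outside an $\cH^\alpha$-null set, which is polar. Outside another polar set, $u^*(z)=0$. At any other point $z$, telescoping with \eqref{eq-poincare} gives
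$$
(u)_{\Omega_t(z)}=O\big(t^{(\alpha-d+p)/p}\big)=o(t^\gamma).
$$
By \eqref{eq-lower}, this forces $\rho(z)>0$.

The gap condition follows, and Theorems \ref{thm-W1p} and \ref{thm-ntm} are proved. \qed

\begin{remark}
If $p>n$, we may choose $\gamma$ with $n-p+\gamma p<0$. The second inequality in \eqref{eq-pack} then gives $\rho(z)\gtrsim r$. So \eqref{eq-W1p} with $p>d$, or solvability in $L^q$ with $q>d-1$, forces a fixed dilate of every ball that meets $\cD$ non-negligibly to be thick.
\end{remark}

\subsection{Proof of Corollary \ref{cor-laplace}}
Let $q>1$. The harmonic functions with $\NT(Du)\in L^q$ form a Banach space under the norm $\|\NT(Du)\|_{L^q}+|u(x_0)|$, where $x_0\in\Omega$ is fixed. For such $u$, both $u$ and $Du$ have non-tangential limits a.e., and these depend continuously on $u$ in $L^q$. Green's formula holds by approximation with smooth subdomains; see \cite{V,K}.

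Suppose that such a $u$ has bounded data $g_\cN$ and Lipschitz data $g_\cD$, the latter extended to a Lipschitz function on $\overline\Omega$. Let $\phi_k$ be $u-g_\cD$ truncated at $\pm k$. Apply Green's formula to $u$ and $\phi_k$ on the subdomains. The boundary terms are dominated by a multiple of $k\NT(Du)$, and they converge to $\int_\cN g_\cN\phi_k\,d\sigma$. Hence
$$
\int_{\{|u-g_\cD|<k\}}|Du|^2\le\int_\Omega|Dg_\cD|^2+2\|g_\cN\|_{L^\infty}\|u-g_\cD\|_{L^1(\p\Omega)}.
$$
Letting $k\to\infty$ shows that $u\in W^{1,2}(\Omega)$. For zero data it shows that $u$ is constant, and hence zero. This proves uniqueness.

If a solution exists for all data, the closed graph theorem gives \eqref{eq-ntm}. The problem is then solvable in the sense of Definition \ref{def-solv}, and Theorem \ref{thm-ntm}(i) gives the gap condition. Conversely, under the gap condition, Theorem \ref{thm-ntm}(ii) solves the problem for a dense set of data. By \eqref{eq-ntm} we can pass to the limit. \qed

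\end{document}
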